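\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\begin{document}
\def\C{\mathbf{C}}
\def\R{\mathbf{R}}
\def\Z{\mathbf{Z}}
\def\Rea{\mathrm{Re}\,}
\def\Ima{\mathrm{Im}\,}
\def\dist{\mathrm{dist}}
\def\db{\overline{\partial}}
\newcommand{\mean}[1]{\langle #1\rangle}
\title{On the conjecture of Drasin and Weitsman}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract}
The largest possible sum of deficiencies of a meromorphic function of order
$\rho$ is shown to be $2-o(1/\rho)$ as $\rho\to\infty$. Three deficient values
are enough for this. It follows that the bound conjectured by Drasin and
Weitsman in 1975 is false.
\end{abstract}

\section{Introduction}

Let $f=g_1/g_0$ be a non-constant meromorphic function in the plane, where
$g=(g_0,g_1)$ is a pair of entire functions. We write $\mean{u}_r$ for the
average of a function $u$ over the circle $|z|=r$. Up to bounded terms, the
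proximity functions are
$$m(r,a,f)=\Bigl\langle\log\frac{\|g\|}{|g_1-ag_0|}\Bigr\rangle_r,\qquad
m(r,\infty,f)=\Bigl\langle\log\frac{\|g\|}{|g_0|}\Bigr\rangle_r,$$
where $\|\cdot\|$ is any norm in $\C^2$. The Nevanlinna characteristic
satisfies
\begin{equation}\label{T}
T(r,f)\leq\mean{\log\|g\|}_r+O(1),\quad r\to\infty,
\end{equation}
with equality if $g_0$ and $g_1$ have no common zeros. The order and the
deficiencies of $f$ are
$$\rho=\limsup_{r\to\infty}\frac{\log T(r,f)}{\log r},\qquad
\delta(a,f)=\liminf_{r\to\infty}\frac{m(r,a,f)}{T(r,f)}.$$
Nevanlinna's defect relation states that $\sum_a\delta(a,f)\leq 2$. The
{\em deficiency problem} asks for
$$S(\rho)=\sup\Bigl\{\sum_a\delta(a,f):\ f\mbox{ has order }\rho\Bigr\}.$$

For $\rho\leq 1$ it was solved by Edrei \cite{Ed}, with the help of
Baernstein's spread relation. For $\rho>1$ the case of equality in the defect
relation is well understood. The sum $2$ is attained when $2\rho$ is an
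integer, and Drasin \cite{D} proved F.~Nevanlinna's conjecture that it is
attained for no other finite order. Eremenko \cite{E} obtained this conclusion
assuming only that the ramification term is $o(T(r,f))$; see \cite{EZ1} for
the recent extension to holomorphic curves.

For the remaining orders, Drasin and Weitsman \cite{DW} constructed functions
with large sums of deficiencies and conjectured that these are extremal. Put
$q=[2\rho]$ and $t=2\rho-q$. Their conjecture is the following
\cite[Problem 1.26]{HL}.
\vspace{.1in}

{\em For $\rho\geq1$ we have $S(\rho)=\max\{\Lambda_1(\rho),\Lambda_2(\rho)\}$,
where}
$$\Lambda_1(\rho)=2-\frac{2\sin(\pi t/2)}{q+2\sin(\pi t/2)},\qquad
\Lambda_2(\rho)=2-\frac{2\cos(\pi t/2)}{q+1}.$$

No progress on this problem is recorded in \cite{HL}. Since
$\sin(\pi t/2)\geq t$ and $\cos(\pi t/2)\geq 1-t$, the conjecture implies
\begin{equation}\label{conj}
S(\rho)\leq 2-\frac{\dist(2\rho,\Z)}{\rho+1}.
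\end{equation}
An estimate of this kind does hold for two values. Edrei and Fuchs \cite{EF}
proved that
\begin{equation}\label{two}
\delta(a,f)+\delta(b,f)\leq 2-c\,\frac{|\sin\pi\rho|}{\rho},
\quad a\neq b,\quad\rho\geq 1,
\end{equation}
with an absolute constant $c>0$, and their bound was improved by Miles and
Shea \cite{MS}. We show that there is no such estimate for three values.
\vspace{.1in}

\noindent
{\bf Theorem 1.} {\em For every $\epsilon>0$ there is $\rho_0$ with the
following property. For each $\rho\geq\rho_0$ there exists a meromorphic
function $f$ such that $T(r,f)\asymp r^\rho$ as $r\to\infty$, and}
$$\delta(0,f)+\delta(1,f)+\delta(\infty,f)\geq 2-\frac{\epsilon}{\rho}.$$

So $\rho(2-S(\rho))\to0$, and comparison with (\ref{conj}) gives
\vspace{.1in}

\noindent
{\bf Corollary.} {\em For every $d>0$, the conjecture of Drasin and Weitsman
fails for all sufficiently large $\rho$ with $\dist(2\rho,\Z)\geq d$.}
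\vspace{.1in}

Here is an informal description of the examples. In the coordinate
$\log z=s+i\theta$, the logarithm of the distance from $f$ to
$\{0,1,\infty\}$ is modeled by $-|\Rea(Az^\rho)|$, where the amplitude $A$ is
periodic in $s$ and does not depend much on $\rho$. The model has to be
single-valued, so the argument of $A$ must change as $\theta$ runs from $-\pi$
to $\pi$. The resulting loss in the defect relation is of the size
$$\frac1\rho\,\sup_s\int|\db A|\,d\theta .$$
For a single-valued amplitude, Stokes' formula bounds this supremum from
below. But our amplitude need only be defined up to sign. We have
$\db A=\db(A^2)/(2A)$, and it is possible to place most of $\db(A^2)$ at
points where $|A|$ is very large. This makes the supremum as small as we
please. The third deficient value is needed because of the branching of $A$.

The amplitude is constructed in sections 2 and 3. In section 4 we pass from
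models of this type to meromorphic functions, and in section 5 we prove
Theorem 1. ``Smooth'' always means $C^\infty$. We fix a smooth function
$\kappa:\C\to[0,1]$ such that $\kappa(w)=0$ for $|w|\leq1/2$ and
$\kappa(w)=1$ for $|w|\geq3/4$.

\section{Cauchy sums on a Cantor set}

We use a variant of the Cantor set of Garnett \cite{G} and Ivanov. It is well
known that Cauchy transforms are large on sets of this type; see Anderson and
Eiderman \cite{AE} for sharp estimates for sums of point masses. We need only
the qualitative statement below.

Let $X_n=\{0,1,2,3\}^n$, and let $X$ be the set of infinite words in the same
alphabet. For a finite or infinite word $x$ we put
$$z_x=\sum_k d_{x_k}4^{-k},\qquad d_0=0,\quad d_1=1+3i,\quad d_2=2,\quad
d_3=3+3i.$$
If $x_1=j$, then $z_x$ belongs to the square $d_j/4+[0,1/4]^2$. These four
squares and their translates by integers are at distances at least $1/4$ from
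each other. Therefore
\begin{equation}\label{sep}
|z_x-z_y\pm1|\geq1/4,\quad\mbox{and}\quad
|z_x-z_y|\geq4^{-k}\ \mbox{ if }\ x_k\neq y_k.
\end{equation}
The intervals $I_x=[\Rea z_x,\Rea z_x+4^{-n})$, $x\in X_n$, form a partition
of $[0,1)$. We call them $4$-adic intervals, and regard them as subsets of
$\R/\Z$. Let
$$G_n(x)=4^{-n}\sum_{y\in X_n,\ y\neq x}\frac{1}{z_x-z_y},\quad x\in X_n.$$

\noindent
{\bf Lemma 1.} {\em For every $L>0$, the number of $x\in X_n$ with
$|G_n(x)|\leq L$ is $o(4^n)$ as $n\to\infty$.}
\vspace{.1in}

{\em Proof.} Let $P$ be the uniform product measure on $X$, and $\sigma$ the
left shift. We define
$$F(x)=\Rea\int_{\{y:\,y_1\neq x_1\}}\frac{dP(y)}{z_x-z_y},\quad x\in X.$$
By (\ref{sep}), $F(x)-F(x')=O(4^{-k})$ when $x$ and $x'$ have the same first
$k$ letters, so $F$ is H\"older continuous. In the sum
$\Rea G_n(x_1\ldots x_n)$, consider the words $y$ whose longest common
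beginning with $x$ has length $k$. By self-similarity and (\ref{sep}), their
contribution is $F(\sigma^kx)+O(4^{k-n})$. Thus
\begin{equation}\label{birk}
\Rea G_n(x_1\ldots x_n)=\sum_{k=0}^{n-1}F(\sigma^kx)+O(1),
\end{equation}
uniformly in $x$ and $n$.

We use the central limit theorem for the shift \cite[Ch.~4]{PP}: if a real
H\"older continuous function $F$ is not of the form $c+h\circ\sigma-h$ with a
constant $c$ and a continuous $h$, then
$$n^{-1/2}\Bigl(\sum_{k=0}^{n-1}F\circ\sigma^k-n\int F\,dP\Bigr)$$
converges in distribution to a normal law with positive variance. A function
$c+h\circ\sigma-h$ takes the same value at all fixed points of $\sigma$. But
$z_{00\ldots}=0$ and $z_{33\ldots}=1+i$, which shows that
$F(00\ldots)<0<F(33\ldots)$. So the theorem applies. The limit law is
continuous, hence the distribution functions converge uniformly. It follows
that the sum in (\ref{birk}) belongs to a given bounded interval with
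probability tending to $0$. This proves the lemma.

\section{Two-valued amplitudes}

In this section $w=s+i\theta$ and $\db=(\partial_s+i\partial_\theta)/2$.

An {\em amplitude} of period $p>0$ is a two-valued function
$A=\chi\sqrt\Phi$ of the following kind. There is a $p$-periodic set
$Z\subset\C$, finite modulo $p$. The function $\Phi$ is smooth and zero-free
in $\C\setminus Z$. The function $\chi:\C\to[0,1]$ is smooth and vanishes in a
neighborhood of $Z$. Both functions have period $p$, and we put $A=0$ on $Z$.

Let $|a|=|b|=1$. We say that $A$ {\em joins $a$ to $b$} if for some $H$ we
have $\chi=1$ for $|\theta|\geq H$, $\Phi=a$ for $\theta\leq-H$, and $\Phi=b$
for $\theta\geq H$. Then the local branches of $A$ are smooth, and their
derivatives of each order are bounded. The {\em cost}
$$E_A(s)=\int_{-\infty}^\infty|\db A(s+i\theta)|\,d\theta$$
does not depend on the choice of branches.
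\vspace{.1in}

\noindent
{\bf Theorem 2.} {\em For every $b$ with $|b|=1$ and every $\eta>0$, there is
an amplitude of period $1$ joining $1$ to $b$ such that $E_A(s)\leq\eta$ for
all $s$.}
\vspace{.1in}

It is essential here that no $s$ is excluded, because deficiencies take
account of all large radii. We first obtain the estimate outside a small set,
whose position we can partly control.
\vspace{.1in}

\noindent
{\bf Lemma 2.} {\em Let $|a|=|b|=1$, $\mu=|a-b|>0$ and $\eta>0$. Let
$J\subset\R/\Z$ be a finite union of $4$-adic intervals, of measure
$|J|\geq1/2$. Then there exist an amplitude $A$ of period $1$ joining $a$ to
$b$, and a finite union $B\subset J$ of $4$-adic intervals, such that
$|B|\leq\eta$ and
$$E_A(s)\leq\eta,\quad s\notin B,\qquad
E_A(s)\leq C_0\sqrt\mu+\eta,\quad s\in B.$$
Here $C_0$ is an absolute constant.}
\vspace{.1in}

{\em Proof.} The letters $C,C_0,C_1$ denote absolute constants. Suppose that
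$J$ consists of intervals of length $4^{-n_0}$. For $n>n_0$, let $Y$ be the
set of $x\in X_n$ with $I_x\subset J$; it has $4^n|J|$ elements. For $x\in Y$
we put
$$w_x=z_x+4^{-n}/2,\qquad D_x=\{w:|w-w_x|\leq r\},\qquad r=4^{-n-1}.$$
The projection of $D_x$ on the real axis is contained in $I_x$. So a vertical
line meets at most one of these discs and their integer translates. Consider
the meromorphic function
$$\Phi_0(w)=a+\frac{b-a}{4^n|J|}\sum_{x\in Y}K(w-w_x),\qquad
K(w)=\frac{1}{1-e^{2\pi iw}}.$$
It has period $1$, and it tends exponentially to $a$ as $\theta\to-\infty$
and to $b$ as $\theta\to+\infty$. In $D_x$ we write
$$\Phi_0(w)=\frac{\beta}{w-w_x}+H_x(w),\qquad
\beta=\frac{i(b-a)}{2\pi4^n|J|},\qquad c_x=H_x(w_x),$$
with holomorphic $H_x$.

By (\ref{sep}), the function $K(w)-i/(2\pi w)$ is bounded on the set of all
differences $z_x-z_y$, and $|z_x-z_y|\geq4^{-n_0}$ when $x\in Y$ and
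$y\in X_n\setminus Y$. Hence
\begin{equation}\label{cx}
c_x=\frac{i(b-a)}{2\pi|J|}\,G_n(x)+O(1),\quad x\in Y,
\end{equation}
where the bound for $O(1)$ is independent of $n$ and $x$. Next,
$|K'(w)|\leq C\,\dist(\Rea w,\Z)^{-2}$, and the real parts of the $w_y$ are
$4^{-n}$-separated modulo $1$. Summation gives $|H_x'|\leq C\mu4^n$ in $D_x$.
Therefore
\begin{equation}\label{osc}
|H_x(w)-c_x|+2|\beta|/r\leq C_1\mu,\quad w\in D_x.
\end{equation}

Now we define $\Phi$ and $\chi$, making all changes periodically. Outside the
discs we put $\Phi=\Phi_0$ and $\chi=1$. In $D_x$ we use
$\kappa_x(w)=\kappa((w-w_x)/r)$, and distinguish two cases.

If $|c_x|\geq2C_1\mu$, we remove the pole:
$$\Phi=\frac{\beta\kappa_x}{w-w_x}+H_x,\qquad\chi=1.$$
Then $|\Phi|\geq|c_x|/2$ by (\ref{osc}), and $|\db\Phi|\leq C\mu/r$. So
$|\db A|\leq C\mu|c_x|^{-1/2}/r$ in $D_x$.

If $|c_x|<2C_1\mu$, we keep $\Phi=\Phi_0$ and put $\chi=\kappa_x$. By
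(\ref{osc}), $|\Phi|\leq3C_1\mu$ on the support of $\db\kappa_x$. So
$|\db A|\leq C\sqrt\mu/r$ in $D_x$, away from the zeros of $\Phi$.

In both cases
\begin{equation}\label{cost}
E_A(s)\leq C_0\min\{\sqrt\mu,\ \mu|c_x|^{-1/2}\},\quad s\in I_x,\quad x\in Y,
\end{equation}
while $E_A(s)=0$ for $s\notin J$. Let $B$ be the union of those $I_x$,
$x\in Y$, for which $|c_x|<(2C_0\mu/\eta)^2$. By (\ref{cx}) and Lemma 1, we
can fix $n$ so that $|B|\leq\eta$. Outside $B$ the cost is at most $\eta/2$.

Two small corrections are needed to obtain an amplitude joining $a$ to $b$.
First, we cut off $\Phi-b$ in the strip $H\leq\theta\leq H+1$, so that
$\Phi=b$ above this strip, and treat $\Phi-a$ in the same way near
$\theta=-H$. For large $H$ this creates no zeros, and adds $O(e^{-2\pi H})$ to
the cost.

Second, let $Z$ be the set of zeros and poles of $\Phi$. They are zeros and
poles of $\Phi_0$, so $Z$ is finite modulo $1$. The function $\chi$ already
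vanishes near the poles. For each zero $\zeta$ we multiply $\chi$ by
$\kappa((w-\zeta)/t)$, with a small $t>0$. As $|\Phi|=O(t)$ for
$|w-\zeta|\leq t$, this adds at most $O(\sqrt t)$ to the cost.

Both estimates are uniform in $s$. Taking $H$ large and $t$ small, we make the
total addition less than $\eta/2$. The lemma is proved.
\vspace{.1in}

{\em Proof of Theorem 2.} We may assume that $\eta<1$. Write $b=e^{i\alpha}$,
$0<\alpha\leq2\pi$, and choose $m\geq2$ so that $C_0\sqrt{2\pi/m}\leq\eta/2$.
For $k=1,\ldots,m$ in turn, we apply Lemma 2 to the points
$e^{i\alpha(k-1)/m}$ and $e^{i\alpha k/m}$, with $\eta/(2m)$ in place of
$\eta$, and obtain an amplitude $A_k$ and a set $B_k$. At step $k$ we take for
$J$ the complement of $B_1\cup\ldots\cup B_{k-1}$, which has measure at least
$1/2$. So the sets $B_k$ are disjoint.

We translate the $A_k$ vertically, so that the strips outside which they are
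constant lie one above another in the order of $k$, and paste them together.
The resulting amplitude joins $1$ to $b$, and its cost is the sum of the costs
of the $A_k$. Each $s$ belongs to at most one $B_k$, so this sum does not
exceed $\eta/2+C_0\sqrt{2\pi/m}\leq\eta$. This completes the proof.

\section{Functions with given proximity to three values}

In the potential-theoretic approach of Eremenko and Sodin \cite{ES}, the
proximity of a meromorphic function to its deficient values is described by
non-negative functions, at most one of which is positive at each point. We
need to go in the opposite direction, in a special case.

Let $\rho>2$ be a non-integer, and $R>1$. We consider functions
$u_0,u_1,u_\infty$ in $\C\setminus\{0\}$, none of them identically zero, and a
smooth positive function $q$ there, with the following properties.
\vspace{.1in}

\noindent
(a) $u_j(Rz)=R^\rho u_j(z)$ and $q(Rz)=R^{\rho-2}q(z)$.
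\vspace{.1in}

\noindent
(b) Every point has a neighborhood in which the three functions $u_j$, taken
in some order, are $V^+,V^-,0$, where $V$ is a smooth real function with
$|\Delta V|<2q$.
\vspace{.1in}

\noindent
Here $V^\pm=\max\{\pm V,0\}$. Neighborhoods as in (b) will be called
{\em charts}. With $dm$ denoting the area element, we put
$$U=u_0+u_1+u_\infty,\qquad
Q(r)=\frac1{2\pi}\int_0^r\Bigl(\int_{|z|<t}q\,dm\Bigr)\frac{dt}{t}.$$

\noindent
{\bf Theorem 3.} {\em Under these assumptions there exist $\lambda>0$ and a
non-constant meromorphic function $f$ such that, as $r\to\infty$,}
\begin{align}
m(r,j,f)&\geq\lambda\mean{u_j}_r-O(r^{\rho-1}),\quad j=0,1,\infty,
\label{mlow}\\
T(r,f)&\leq\lambda\bigl(\mean{U}_r/2+Q(r)\bigr)+O(\log r).\label{Tup}
\end{align}

The proof is an instance of H\"ormander's method of correcting an approximate
solution by means of the $\db$-equation. A recent application of this method
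to deficiencies is \cite{EZ2}. Our weight is diagonal only locally, so we
solve the equation with a Cauchy kernel carrying a weight factor, a device
used in \cite{BA}.
\vspace{.1in}

{\em Proof.} Let $\phi$ be the canonical potential of genus $[\rho]$,
$$\phi(z)=\frac1{2\pi}\int_\C\Bigl(\log\Bigl|1-\frac z\zeta\Bigr|
+\Rea\sum_{k=1}^{[\rho]}\frac{z^k}{k\zeta^k}\Bigr)q(\zeta)\,dm(\zeta).$$
The integral converges because $[\rho]<\rho<[\rho]+1$. The function $\phi$ is
smooth in $\C\setminus\{0\}$, and
$$\Delta\phi=q,\qquad\phi(Rz)=R^\rho\phi(z),\qquad\mean{\phi}_r=Q(r).$$
In each chart, the functions $\phi\pm V/2$ have positive Laplacians.

We cover the annulus $1/4\leq|z|\leq R$ by finitely many charts, each
relatively compact in a larger one, and take their images under
$z\mapsto R^kz$, $k\geq0$. To deal with the origin, we replace $u_j,V,\phi$ by
$$\kappa u_j,\qquad\kappa V,\qquad\kappa\phi+C_2\log(1+|z|^2),$$
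keeping the old notation, and add the chart $|z|<1/2$ with $V=0$. If $C_2$ is
large, the Laplacians of $\phi\pm V/2$ are still positive on the closures of
all charts. For $r\geq1$, the averages of the $u_j$ are unchanged, and
$\mean{\phi}_r=Q(r)+O(\log r)$.

Let $v=\phi+U/2$ and $\tau(z)=1+|z|$. In a chart where $u_j=V^+$ and
$u_k=V^-$, the functions
$$\psi_j=v-u_j=\phi-V/2,\qquad\psi_k=v-u_k=\phi+V/2$$
are smooth. By compactness and (a), there is $r_0\in(0,1/4)$ such that every
disc $B(\zeta)=\{z:|z-\zeta|<r_0\tau(\zeta)\}$ lies in one of our charts, and
in this disc
\begin{equation}\label{der}
\Delta\psi_l\geq c\,\tau(\zeta)^{\rho-2},\qquad
|\nabla^3\psi_l|\leq C\tau(\zeta)^{\rho-3},\qquad l=j,k.
\end{equation}
Here and below $c,C$ are positive constants independent of $z$ and $\zeta$,
and also of $\lambda$ until $\lambda$ is fixed. We enumerate the charts and
assign to $\zeta$ the first one which contains $B(\zeta)$. Notice also that
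$v$ is locally Lipschitz, with $|\nabla v|\leq C\tau^{\rho-1}$.

For $\xi=(\xi_0,\xi_1)\in\C^2$ we put
$$\ell_0(\xi)=\xi_1,\qquad\ell_1(\xi)=\xi_1-\xi_0,\qquad
\ell_\infty(\xi)=\xi_0,$$
and define the norms
$$\|\xi\|=\max_l|\ell_l(\xi)|,\qquad
|\xi|_z=\max_l|\ell_l(\xi)|\,e^{\lambda(u_l(z)-v(z))}.$$
The modulus of each of the three forms is at most the sum of the moduli of the
other two. So in a chart as above,
\begin{equation}\label{norm}
\max_{l=j,k}|\ell_l(\xi)|e^{-\lambda\psi_l(z)}\leq|\xi|_z\leq
2\max_{l=j,k}|\ell_l(\xi)|e^{-\lambda\psi_l(z)}.
\end{equation}

Using the chart assigned to $\zeta$, we define a linear map $P(z,\zeta)$ of
$\C^2$ by
$$\ell_l(P(z,\zeta)\xi)=e^{\lambda h_l(z,\zeta)}\ell_l(\xi),\quad l=j,k,$$
where
$h_l(z,\zeta)=2\partial\psi_l(\zeta)(z-\zeta)+\partial^2\psi_l(\zeta)(z-\zeta)^2$.
It is holomorphic in $z$ and measurable in $\zeta$, and $P(\zeta,\zeta)$ is
the identity. After decreasing $r_0$, Taylor's formula and (\ref{der}) give
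$$\psi_l(z)-\psi_l(\zeta)-\Rea h_l(z,\zeta)\geq
c\,\tau(\zeta)^{\rho-2}|z-\zeta|^2,\quad z\in B(\zeta).$$
In view of (\ref{norm}), this implies
\begin{equation}\label{gauss}
|P(z,\zeta)\xi|_z\leq
2\exp\bigl(-c\lambda\tau(\zeta)^{\rho-2}|z-\zeta|^2\bigr)|\xi|_\zeta,
\quad z\in B(\zeta).
\end{equation}

Consider the Banach space of measurable $F:\C\to\C^2$ with finite norm
$\|F\|_*=\mathrm{ess\,sup}\;\tau(z)|F(z)|_z$. With $\omega=1-\kappa$, we put
$$\mathcal{S}F(z)=\frac1\pi\int_\C
\omega\Bigl(\frac{z-\zeta}{r_0\tau(\zeta)}\Bigr)
\frac{P(z,\zeta)F(\zeta)}{z-\zeta}\,dm(\zeta).$$
On the support of the kernel we have $\tau(z)\asymp\tau(\zeta)$. In the sense
of distributions, $\db\mathcal{S}F=F+\mathcal{R}F$, where $\mathcal{R}$ is
obtained by applying $\db_z$ to the factor $\omega$. The kernel of
$\mathcal{R}$ vanishes unless
$r_0\tau(\zeta)/2\leq|z-\zeta|\leq r_0\tau(\zeta)$, and there its scalar
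factor is $O(\tau(\zeta)^{-2})$. So (\ref{gauss}) gives
$\|\mathcal{R}F\|_*\leq Ce^{-c\lambda}\|F\|_*$. We fix $\lambda$ so large that
$\mathcal{R}$ has norm at most $1/2$. Using (\ref{gauss}) again, we obtain
$$|\mathcal{S}F(z)|_z\leq\frac{C\|F\|_*}{\tau(z)}
\int_0^\infty e^{-c\tau(z)^{\rho-2}t^2}dt\leq C\|F\|_*\tau(z)^{-\rho/2}.$$
Thus for every $F$ in our space, the function
$G=\mathcal{S}(I+\mathcal{R})^{-1}F$ satisfies
\begin{equation}\label{solve}
\db G=F,\qquad|G(z)|_z\leq C\|F\|_*\tau(z)^{-\rho/2}.
\end{equation}

At each point $\zeta$ of the lattice $\Z+i\Z$, at most one $u_l$ is positive.
We choose a vector $\xi(\zeta)$ with $\|\xi(\zeta)\|=e^{\lambda v(\zeta)}$
which is annihilated by the corresponding form $\ell_l$, if there is one. Then
$|\xi(\zeta)|_\zeta=1$. The terms of the sum
$$g^*(z)=\sum_{\zeta\in\Z+i\Z}\omega\Bigl(\frac{z-\zeta}{r_0}\Bigr)
P(z,\zeta)\xi(\zeta)$$
have disjoint supports, and (\ref{gauss}) shows that
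$$|g^*(z)|_z\leq2,\qquad|\db g^*(z)|_z\leq C\exp(-c\,\tau(z)^{\rho-2}).$$
As $\rho>2$, we can apply (\ref{solve}) to $F=\db g^*$. Then $g=g^*-G$
coincides almost everywhere with an entire map $g=(g_0,g_1)$, and the estimate
for $g^*-g$ holds everywhere by continuity. Since
$\|\xi\|\leq e^{\lambda v(z)}|\xi|_z$, we conclude that
\begin{equation}\label{upper}
|\ell_l(g(z))|\leq Ce^{\lambda(v(z)-u_l(z))},\quad z\in\C,\quad l=0,1,\infty,
\end{equation}
and
\begin{equation}\label{lower}
\|g(\zeta)\|\geq e^{\lambda v(\zeta)}/2\quad
\mbox{for all but finitely many }\zeta\in\Z+i\Z.
\end{equation}

Let $f=g_1/g_0$. If $f$ were constant, finite or infinite, we would have
$\|g\|\leq C|\ell_l(g)|$ for some $l$. Then (\ref{upper}) and (\ref{lower})
would make $u_l$ bounded on the lattice. This contradicts (a), because $u_l$
is continuous and not identically zero. So $f$ is not constant, and
(\ref{Tup}) follows from (\ref{T}) and (\ref{upper}).

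It remains to prove (\ref{mlow}). By (\ref{upper}), the function
$y=\lambda v-\log\|g\|+\log C$ is non-negative. As $\log\|g\|$ is subharmonic,
(\ref{lower}) and the bound for $\nabla v$ imply that the integral of $y$ over
the unit disc centered at a large lattice point $\zeta$ is
$O(|\zeta|^{\rho-1})$. The annulus $r-1<|z|<r$ is covered by $O(r)$ such
discs. So $\mean{y}_t=O(r^{\rho-1})$ for some $t\in(r-1,r)$, and
$$\mean{\log\|g\|}_r\geq\mean{\log\|g\|}_t\geq
\lambda\mean{v}_r-O(r^{\rho-1}).$$
Combined with (\ref{upper}), this gives (\ref{mlow}) and proves Theorem 3.

\section{Construction of the examples}

{\em Proof of Theorem 1.} For integer $\rho$ we can take $f(z)=\exp z^\rho$,
so we assume that $\rho$ is not an integer. Fix $\eta\in(0,1/10)$ and $\gamma$
with $|\gamma|=1$. We consider those $\rho$ for which there is a real $\nu$
with
\begin{equation}\label{nu}
|\nu-\rho|\leq\eta,\qquad e^{-2\pi i\nu}=\gamma.
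\end{equation}
For all sufficiently large $\rho$ of this kind we will obtain the sum of
deficiencies at least $2-53\eta/\rho$. This is enough, because for a given
$\eta$ finitely many $\gamma$ cover all $\rho$.
\vspace{.1in}

{\em Step 1. Choice of branches.} Take an amplitude joining $1$ to $\gamma^2$
with cost at most $\eta$, as in Theorem 2. Replacing $A(w)$ by $A(w/p)$
changes neither $\sup E_A$ nor $\sup|A|$. With a small $p$ we obtain an
amplitude of period $p$ for which $\chi=1$ and $\Phi$ is constant in each of
the half-planes $\pm\theta\geq1/2$, and
$$M_0(s)=\frac1{2\pi}\int_{-\pi}^\pi|A(s+i\theta)|\,d\theta
\quad\mbox{satisfies}\quad|M_0-1|\leq\eta.$$

We cut the strip $|\theta|\leq\pi$ along the horizontal lines through the
points of $Z$, and along the line $\theta=1$. In each of the finitely many
resulting strips we choose a branch of $\sqrt\Phi$, in such a way that $A=1$
near $\theta=-\pi$ and $A=\gamma$ for $\theta>1$. From now on $A$ denotes this
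single-valued function. It has period $2p$.

The set $Z$ divides the cuts into intervals. Along each interval, the branches
on the two sides either agree or differ by sign. In the second case we call
the interval a {\em seam}. Let $D_0(s)$ be the sum of the values of $|A|$ at
those points of the seams whose real part is $s$. Since $A$ vanishes near $Z$,
the functions $D_0$ and $M_0$ are smooth, and they have period $2p$.
\vspace{.1in}

{\em Step 2. Equalization.} Each seam will carry a thin region where $f$ is
close to $1$. The share of these regions in the total proximity has to be
almost independent of the radius, and we now arrange this.

Choose an even $N>0$ such that $D_0\leq\eta N$. Let $\psi(\theta)$ be a smooth
function supported in $[2,2+t]$, where $0<t<1$, such that $0\leq\psi\leq1$,
$\int|\psi'|=2$, and $\psi=1$ on some open interval. Put
$$k=\frac1{2\pi}\int\psi\,d\theta<\frac12,\qquad
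h(s)=\frac{M_0(s)-1-D_0(s)/N}{1-k}.$$
Then $|h|\leq4\eta$, and $h'$ has a bound independent of $t$. For $\theta>1$
we replace $A=\gamma$ by $\gamma(1+h(s)\psi(\theta))$. This adds at most
$|h|+t|h'|/2$ to the cost, and we choose $t$ so that the addition is at most
$5\eta$. Then we draw $N$ horizontal lines in the interior of the set where
$\psi=1$, and reverse the sign of $A$ on crossing each of them. These lines
are new seams. As $N$ is even, we still have $A=\gamma$ near $\theta=\pi$.

Let $M$ and $D$ be defined for the new function $A$ in the same way as $M_0$
and $D_0$. Then $M=M_0+kh$ and $D=D_0+N(1+h)$. By our choice of $h$,
\begin{equation}\label{equal}
D(s)=NM(s),\qquad|M(s)-1|\leq3\eta,\qquad
\int_{-\pi}^\pi|\db A|\,d\theta\leq6\eta
\end{equation}
for all $s$. Derivatives of $A$ always mean derivatives of its smooth local
branches.

Nothing so far depends on $\rho$. In Steps 3 and 4 the symbols $O$ and $o$
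refer to $\rho\to\infty$ with $A$ fixed, and they are uniform in $s$.
\vspace{.1in}

{\em Step 3. The functions $u_j$.} Let
$$V=\Rea\bigl(Ae^{\rho s+i\nu\theta}\bigr),\qquad U=|V|.$$
By (\ref{nu}), the expressions for $V$ near $\theta=\pi$ and near
$\theta=-\pi$ agree. So $V$ is a function on the cylinder $\C/2\pi i\Z$. It is
smooth except on the seams, where it changes sign.

Choose $d>0$ so small that $A=0$ in the squares of side $4d$ centered at the
points of $Z$, and that $4d$ is less than the distances between the points of
$Z$, and between the lines formed by the cuts, the new seams, and
$\theta=1/2,\ \theta=\pm\pi$. To a seam $\{s+i\theta_0:s'<s<s''\}$ we assign
the rectangle
$$\Pi=\{s+i\theta:\ s'+d\leq s\leq s''-d,\ |\theta-\theta_0|\leq d\},$$
which is a strip if the seam is a whole line. These rectangles are disjoint
and do not meet $Z$. The function $A$ vanishes near their vertical sides, and
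near the parts of the seams which they do not cover.

The branch of $A$ below the seam extends to $\Pi$ as $A_*=|A|e^{i\alpha}$,
with a smooth real $\alpha$. If the seam is a whole line, $\alpha$ is
constant. We choose the functions $\alpha$ periodically, so they are bounded
together with their derivatives. Put
$$V_*=e^{\rho s}|A|\cos(\nu\theta+\alpha),\qquad
L=\{w\in\Pi:|\nu\theta+\alpha-\pi n|<\pi/2\},$$
where $n=[\nu\theta_0/\pi]$. For large $\rho$, the phase $\nu\theta+\alpha$
increases with $\theta$. So $L$ is a band between two smooth graphs, at
distance $O(1/\rho)$ from the seam.

We define $W=V$ outside the rectangles, and in each rectangle we put
$$W=V_*\ \mbox{ below }L,\qquad W=0\ \mbox{ in }L,\qquad
W=-V_*\ \mbox{ above }L.$$
These definitions agree near the boundary of $\Pi$. Finally, let
$$u_0=W^+,\qquad u_\infty=W^-,\qquad u_1=U-|W|.$$
So $u_1=U$ in the bands, $u_1=0$ elsewhere, and $u_0+u_1+u_\infty=U$.

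Near every point, these three functions are the positive part of a smooth
branch of $\pm V$, its negative part, and zero. This is clear inside the
bands, outside their closures, and where $A$ vanishes identically. On an edge
of a band, $\cos(\nu\theta+\alpha)$ changes sign. So near such a point $u_1$
is one of $V_*^+,V_*^-$, the other one coincides with $u_0$ or $u_\infty$, and
the third function is zero.
\vspace{.1in}

{\em Step 4. Estimates.} We claim that
\begin{align}
e^{-\rho s}\int_{-\pi}^\pi U\,d\theta&=4M(s)+o(1),\label{e1}\\
e^{-\rho s}\int_{-\pi}^\pi u_1\,d\theta&=\frac{2D(s)+o(1)}{\rho},\label{e2}\\
e^{-\rho s}\int_{-\pi}^\pi(u_0-u_\infty)\,d\theta&=O(\rho^{-2}).\label{e3}
\end{align}
The first relation holds because $A$ is uniformly continuous up to sign, and
the mean value of $|\cos|$ is $2/\pi$. For the second one, we take the phase
as the variable of integration in each band. The contribution of the band is
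then seen to be $2|A(s+i\theta_0)|/\rho+O(\rho^{-2})$.

To prove (\ref{e3}), we fix $s$. Removing the bands from $[-\pi,\pi]$ leaves a
bounded number of intervals. On each of them
$e^{-\rho s}W=\Rea(\tilde Ae^{i\nu\theta})$, where $\tilde A$ is a smooth
branch of $\pm A$. Two integrations by parts show that the integral over such
an interval is the increment of $\nu^{-1}\Ima(\tilde Ae^{i\nu\theta})$, up to
$O(\rho^{-2})$. The terms at $\theta=\pm\pi$ cancel by (\ref{nu}). At the
lower edge of a band we have $\tilde A=A_*$, and the phase is $\pi n-\pi/2$.
At the upper edge $\tilde A=-A_*$, and the phase is $\pi n+\pi/2$. At both
edges, therefore,
$$\Ima(\tilde Ae^{i\nu\theta})=(-1)^{n+1}|A|.$$
These two terms enter with opposite signs, and the values of $|A|$ at the two
edges differ by $O(1/\rho)$. This proves (\ref{e3}).

Next, for every local branch,
$$\Delta_w\bigl(Ae^{\rho s+i\nu\theta}\bigr)=
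\bigl(4\rho\,\db A+(\rho^2-\nu^2)A+2i(\nu-\rho)\partial_\theta A+\Delta_wA\bigr)
e^{\rho s+i\nu\theta}.$$
The function $e^{-\rho s}|\Delta_wV|$ does not depend on the branch; it is
continuous and has period $2p$. By (\ref{nu}) and (\ref{equal}),
$$e^{-\rho s}\int_{-\pi}^\pi|\Delta_wV|\,d\theta\leq
24\eta\rho+8\pi\eta\rho+O(1)\leq50\eta\rho$$
for large $\rho$. So there is a smooth function $q_1$ on the cylinder, of
period $2p$, such that
\begin{equation}\label{q1}
2q_1>e^{-\rho s}|\Delta_wV|,\qquad\int_{-\pi}^\pi q_1\,d\theta\leq26\eta\rho.
\end{equation}

Now we pass to the variable $z=e^w$. The functions $u_j$ and
$q=q_1|z|^{\rho-2}$ satisfy (a) and (b) of section 4, with $R=e^{2p}$. From
(\ref{equal}), (\ref{e1}) and (\ref{q1}) we obtain, for large $\rho$ and all
$r>0$,
\begin{equation}\label{Q}
\frac{r^\rho}{\pi}\leq\mean{U}_r\leq r^\rho,\qquad
Q(r)\leq\frac{13\eta}{\pi\rho}\,r^\rho\leq\frac{13\eta}{\rho}\mean{U}_r.
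\end{equation}
Since $D=NM$, relations (\ref{e1})--(\ref{e3}) give, uniformly in $r$,
$$\frac{\mean{u_1}_r}{\mean{U}_r}=\frac{N+o(1)}{2\rho},\qquad
\frac{\mean{u_j}_r}{\mean{U}_r}=\frac12-\frac{N+o(1)}{4\rho},
\quad j=0,\infty.$$
In particular, no $u_j$ is identically zero, and for large $\rho$
\begin{equation}\label{inf}
\sum_{j=0,1,\infty}\ \inf_{r>0}\frac{\mean{u_j}_r}{\mean{U}_r}\geq
1-\frac{\eta}{2\rho}.
\end{equation}

{\em Step 5. Conclusion.} We fix a sufficiently large $\rho$ and apply
Theorem 3. By (\ref{mlow}), (\ref{Tup}), (\ref{Q}) and the First Main Theorem,
the resulting function satisfies $T(r,f)\asymp r^\rho$, and
$$\delta(j,f)\geq\frac{2}{1+26\eta/\rho}\
\inf_{r>0}\frac{\mean{u_j}_r}{\mean{U}_r},\quad j=0,1,\infty.$$
Together with (\ref{inf}), this gives
$$\delta(0,f)+\delta(1,f)+\delta(\infty,f)\geq
2\Bigl(1-\frac{26\eta}{\rho}\Bigr)\Bigl(1-\frac{\eta}{2\rho}\Bigr)\geq
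2-\frac{53\eta}{\rho}.$$
Theorem 1 is proved.
\vspace{.1in}

\noindent
{\bf Remarks.} 1. A fractional-linear transformation replaces $0,1,\infty$ by
any three distinct values. By (\ref{two}), the number three cannot be reduced.

2. Let $N_1(r,f)$ be the counting function of the critical points. The Second
Main Theorem shows that the functions of Theorem 1 satisfy
$$\limsup_{r\to\infty}\frac{N_1(r,f)}{T(r,f)}\leq\frac{\epsilon}{\rho}.$$
So the theorem of \cite{E} has no quantitative form with the lower bound
$c\,\dist(2\rho,\Z)/\rho$ for this upper limit and an absolute constant $c>0$.

3. We have not estimated $\rho_0$, and Theorem 1 says nothing about small
orders or about orders very close to a given half-integer. The exact value of
$S(\rho)$, and the rate at which $\rho(2-S(\rho))$ tends to zero, are not
determined here.

\end{document}
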